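\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sgn{\operatorname{sgn}}
\def\divider#1{\medskip\noindent$\bullet\quad${\bf #1}\par\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Uniform bounds for the 1D defocusing NLS below the energy norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $H^s$ solution, $0<s<1$, of the defocusing equation $iu_t+u_{xx}=|u|^{p-1}u$ on $\R$, $3\le p<5$, is bounded in $H^s$ for all time, and that its $H^s$ norm has a limit as $t\to\pm\infty$. No smallness, spatial decay or integrability is needed. We also obtain a uniform bound in $H^2$, and polynomial bounds for all $0<s<1$ in the focusing case. The main tool is a modified energy in which the product $u(x+h)\overline{u(x)}$ is weighted by a function of the mass lying between $x$ and $x+h$.
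\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size, at large times, of solutions to the Cauchy problem
\begin{equation}\label{nls}
iu_t+u_{xx}=g(|u|^2)u,\qquad u(0)=u_0
\end{equation}
on the real line. Unless we say otherwise, $g$ is a real $C^1$ function on $[0,\infty)$ with
\begin{equation}\label{hyp}
g(0)=0,\qquad |g'(\rho)|\le K(1+\rho)^\kappa\quad\text{for some }K>0,\ 0\le\kappa<1.
\end{equation}
We call the equation \emph{defocusing} if $g'\ge0$. The main examples are the nonlinearities $\pm|u|^{p-1}u$ with $3\le p<5$, for which $\kappa=(p-3)/2$. Sums of such powers, and the saturated nonlinearity $|u|^2u/(1+|u|^2)$, are also included.

The problem is globally well-posed in $L^2$ \cite{Ts}, \cite{Caz}. Conservation of the mass and the energy controls the $L^2$ and $H^1$ norms, but one cannot interpolate between these bounds for a nonlinear flow. For the cubic equation, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1} showed that the $H^s$ norm, $0<s<1$, grows at most like $|t|^{2s+}$. In \cite{CKSTT2} they obtained polynomial bounds for general defocusing powers when $s$ is close to $1$, and left open whether the growth is even polynomial for small $s$.

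Uniform bounds have since been proved at both ends of the range $3\le p\le5$. For $p=3$ they come from complete integrability \cite{KT}, \cite{KVZ}. For the defocusing quintic equation they come from scattering \cite{Do}; see \cite{Na} for $p>5$. In between there is no known integrable structure, and scattering is known under spatial decay assumptions \cite{TY}, \cite{BGTV} but not for general data in Sobolev spaces. Our main result closes this gap in the defocusing case.

\begin{theorem}\label{main}
Assume \eqref{hyp} and $g'\ge0$. If $0<s<1$ and $u_0\in H^s$, then
\begin{equation}\label{unif}
\sup_{t\in\R}\|u(t)\|_{H^s}\le C(s,K,\kappa,\|u_0\|_2)\,\|u_0\|_{H^s}.
\end{equation}
More precisely, for all $u_0\in L^2$, $t\in\R$ and $N>0$,
\begin{equation}\label{kfun}
\int\min(\xi^2,N^2)|\hat u(t,\xi)|^2\,d\xi\le C\int\min(\xi^2,N^2)|\hat u_0(\xi)|^2\,d\xi+C\|u_0\|_2^2,
\end{equation}
where $C$ depends only on $K$, $\kappa$ and an upper bound for $\|u_0\|_2$.
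\end{theorem}

In particular the zero solution is stable in $H^s$ for all time. As far as we know, \eqref{unif} is new for every $3<p<5$ and every $0<s<1$, even for small data.

The $I$-method of \cite{CKSTT1} pays a fixed error on each unit time interval. To reach infinite times one must instead bound the error by a quantity which is integrable in time. Interaction Morawetz estimates supply such quantities. They were introduced in \cite{CKSTT3}, and in one dimension are due to Planchon and Vega \cite{PV} and Colliander, Grillakis and Tzirakis \cite{CGT}. The work closest to ours is that of Ifrim and Tataru \cite{IT} (see also \cite{IMT}), on small solutions of equations with a trilinear defocusing nonlinearity. They correct frequency localized densities by quartic terms and close a bootstrap with interaction Morawetz estimates for the corrected densities. We take this strategy from them, together with the bilinear norm in Theorem \ref{asymp} below.

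Their corrections are found by dividing multilinear symbols, which is not possible for a fractional power. The new ingredient here is a correction in physical space. We replace $u(x+h)\overline{u(x)}$ by
$$u(x+h)\overline{u(x)}\Bigl[1-\frac{h^2}2\,b\Bigl(\frac1h\int_x^{x+h}|u|^2\Bigr)\Bigr],$$
where $b(\rho)$ is essentially the average of $g$ on $[0,\rho]$.\footnote{On slowly modulated plane waves this is the start of the expansion of an entropy for isentropic gas dynamics; compare \cite{LPT}.} Because the mass is measured exactly between the two points, an algebraic identity, \eqref{key}, shows that the new density is conserved up to an error which is quadratic in the Morawetz quantities. All the estimates are then made at a fixed time.

The same argument gives information on the asymptotics of every $L^2$ solution.

\begin{theorem}\label{asymp}
Assume \eqref{hyp} and $g'\ge0$, and let $u_0\in L^2$.

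(i) For each $a\in\R$,
$$\bigl\|\partial_x\bigl(u(\cdot+a)\bar u\bigr)\bigr\|_{L^2_tH^{-1/2}_x(\R\times\R)}^2+\iint\min(|u|^6,|u|^8)\,dx\,dt\le C(a,K,\kappa,\|u_0\|_2).$$

(ii) As $t\to\pm\infty$, the measures $|\hat u(t,\xi)|^2d\xi$ converge weakly to measures of total mass $\|u_0\|_2^2$. If $u_0\in H^s$ with $0<s<1$, then $\|u(t)\|_{H^s}$ converges.
\end{theorem}

Above the energy norm the growth question goes back to \cite{Bo}, \cite{St}; see \cite{BPTV} for recent polynomial bounds on the circle. A differential version of our correction shows that on the line there is no growth in $H^2$. Here \eqref{hyp} is not needed.

\begin{theorem}\label{h2}
Let $g\in C^1[0,\infty)\cap C^2(0,\infty)$, with $g(0)=0$, $g'\ge0$ and $\rho g''(\rho)$ bounded near $0$. If $u_0\in H^2$, then
$$\sup_{t\in\R}\|u(t)\|_{H^2}\le C(g,\|u_0\|_{H^1})(1+\|u_0\|_{H^2}).$$
\end{theorem}

Without the sign condition we still get polynomial bounds for all $0<s<1$.

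\begin{theorem}\label{foc}
Assume only \eqref{hyp}. If $0<s<1$ and $u_0\in H^s$, then
$$\|u(t)\|_{H^s}\le C(s,K,\kappa,\|u_0\|_2)\bigl(\|u_0\|_{H^s}+(1+|t|)^{s/(2-\kappa)}\|u_0\|_2\bigr).$$
\end{theorem}

For $\pm|u|^{p-1}u$ the exponent is $2s/(7-p)$. This answers the question of \cite{CKSTT2} on small $s$, in one dimension and for $3\le p<5$, with either sign.

We do not prove scattering, and we do not treat $p<3$, higher dimensions, or data which are only in $H^s$ with $1<s<2$. Nor do we obtain orbital stability of ground states for all time in the focusing case: for a soliton, the integrals in Theorem \ref{asymp}(i) are infinite.

\section{Notation}\label{notation}

The symbol $\lesssim$ denotes an inequality up to a constant, whose dependence is stated in each section, and $\sim$ means that it holds in both directions. The Fourier transform is $\hat f(\xi):=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$. We write $\tau_af:=f(\cdot+a)$ and $\delta_af:=\tau_af-f$, and define
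$$\|f\|_X^2:=\int_{-1}^1\|\delta_af\|_2^2\,\frac{da}{a^2}\sim\int\min(|k|,k^2)|\hat f(k)|^2\,dk\sim\|f_x\|_{H^{-1/2}}^2.$$
Composition with a Lipschitz function multiplies this norm by at most the Lipschitz constant, and averaging over translates does not increase it. By Plancherel, $\|f\|_{H^{1/2}}\sim\|f\|_2+\|f\|_X$, and
\begin{gather}
\|\delta_af\|_2^2\lesssim(|a|+a^2)\|f\|_X^2,\label{diff}\\
\Bigl|\int f_1\,\partial_xf_2\Bigr|=\Bigl|\int f_2\,\partial_xf_1\Bigr|\lesssim\|f_1\|_{H^{1/2}}\|f_2\|_X.\label{dual}
\end{gather}

Put $\Psi(y):=\min(y^3,y^4)$ for $y\ge0$, and let $\mathcal M$ be the uncentred Hardy--Littlewood maximal operator. Splitting $f$ at height $1$ and using the maximal theorem on $L^3$ and $L^4$ gives
\begin{equation}\label{max}
\int\Psi(\mathcal Mf)\lesssim\int\Psi(|f|).
\end{equation}

For a solution $u$ we set
$$\rho:=|u|^2,\quad V:=g(\rho),\quad\Gamma_h:=(\tau_hu)\bar u,\quad J_h:=-i\bigl((\tau_hu_x)\bar u-(\tau_hu)\bar u_x\bigr).$$
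Thus $\Gamma_0=\rho$ and $\int\Gamma_h\,dx=\int e^{ih\xi}|\hat u|^2d\xi$. From \eqref{nls},
\begin{equation}\label{gamma}
\partial_t\Gamma_h+\partial_xJ_h=-i(\delta_hV)\Gamma_h.
\end{equation}

We use the following standard facts \cite{Ts}, \cite{Caz}. Under \eqref{hyp}, the solution is constructed by contraction in $C_tL^2_x\cap L^4_tL^\infty_x$, with the nonlinearity in $L^1_tL^2_x$, on time intervals whose length depends only on $K$, $\kappa$ and the conserved mass. If $g$ is smooth and $u_0$ is Schwartz, then $u$ is smooth and Schwartz in $x$; we call such solutions \emph{regular}. For a general $g$, put
\begin{equation}\label{moll}
g_n(\rho):=\int_0^1\varphi(y)\bigl(g(\rho+y/n)-g(y/n)\bigr)\,dy,
\end{equation}
with $0\le\varphi\in C_c^\infty(0,1)$ of integral $1$. Then $g_n$ is smooth, obeys \eqref{hyp} with $2K$, is defocusing if $g$ is, and $|g_n-g|\le Cn^{-1}(1+\rho)^\kappa$. So the contraction estimates show that every $L^2$ solution is a limit of regular solutions in $C([-T,T];L^2)$, for each $T$.

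\section{Proof of Theorem \ref{main}}\label{main-sec}

\divider{Step 0. Reductions, and the modified energy.}

By approximation and time reversal it is enough to prove \eqref{kfun} for regular solutions on an interval $[0,T]$, with constants independent of $T$. Dividing $u$ by $\|u_0\|_2$ only changes $K$, so we assume $\|u_0\|_2=1$.

We shall work at frequency $1$ and recover other frequencies by scaling. Let
$$\Phi(t):=\int\min(1,\xi^2)|\hat u(t,\xi)|^2\,d\xi,\qquad\mu(t):=\sup_x\int_x^{x+1}\rho(t,y)\,dy.$$
Suppose that for some $0<\theta\le1$, $\eps>0$ and $\frac12\le\nu<1$ we have
\begin{equation}\label{unit}
\Phi(t)\le\theta^2\text{ on }[0,T],\qquad|g'(\rho)|\le\eps(1+\rho/\theta)^\nu\text{ for }\rho\ge0.
\end{equation}
Except in Step 1, implicit constants in this section depend only on $\nu$. Split $u$ at $|\xi|=1$, and apply $\|f\|_\infty^2\le\|f\|_2\|f_x\|_2$ to the low frequencies. This gives $\mu\le4\theta$.

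Write $g=g_0+g_1$, where $g_0(0)=0$ and $g_0'(\rho):=g'(\min(\rho,16\theta))$. Then
\begin{equation}\label{split}
|g_0'|\lesssim\eps,\qquad g_1=0\text{ on }[0,16\theta],\qquad|g_1'(\rho)|\lesssim\eps(\rho/\theta)^\nu.
\end{equation}
The function $b(\rho):=\rho^{-1}\int_0^\rho g_0$ belongs to $C^2[0,\infty)$ and satisfies
\begin{equation}\label{b}
b'(\rho)=\frac1{\rho^2}\int_0^\rho yg_0'(y)\,dy,\qquad\rho b''+2b'=g_0',\qquad|b/\rho|+|b'|+|\rho b''|\lesssim\eps.
\end{equation}
For $0<h\le1$ define
\begin{gather*}
m:=\int_x^{x+h}\rho,\qquad r:=\frac mh,\qquad\sigma:=\rho+\tau_h\rho,\\
\Theta:=1-\frac{h^2}2b(r),\qquad A_h:=\Theta\Gamma_h.
\end{gather*}
We often drop the subscript $h$. Note that $|\Gamma|\le\sigma/2$, and
\begin{equation}\label{theta}
|\Theta-1|\lesssim\eps hm\le\eps h\mu,\qquad|\Theta_x|\lesssim\eps h\sigma,\qquad\|A-\Gamma\|_1\lesssim\eps h\mu.
\end{equation}
The \emph{modified energy} is
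$$E(t):=1-\int_0^1\Re\int A_h\,dx\,dh.$$
By \eqref{theta},
\begin{equation}\label{compare}
E(t)=\int\Bigl(1-\frac{\sin\xi}\xi\Bigr)|\hat u(t,\xi)|^2\,d\xi+O(\eps\theta),
\end{equation}
and the integral here is comparable to $\Phi(t)$. The following almost conservation law does not deteriorate with $T$.

\begin{lemma}\label{ac}
Assume \eqref{unit}, with $g'\ge0$ and $\eps$ sufficiently small depending on $\nu$. Then
\begin{gather}
|E(t)-E(0)|\lesssim\eps\theta\qquad(0\le t\le T),\label{incr}\\
\int_0^T\|\Gamma_a\|_X^2\,dt\lesssim(1+a)^2\theta\qquad(a\ge0).\label{mor}
\end{gather}
\end{lemma}

\divider{Step 1. Lemma \ref{ac} implies the theorem.}

Here constants may depend on $K$ and $\kappa$. Since \eqref{kfun} is trivial for bounded $N$, let $\ell:=1/N$ be small. The function $u_\ell(t,x):=\ell^{1/2}u(\ell^2t,\ell x)$ has mass $1$, and solves \eqref{nls} on $[0,T/\ell^2]$ with $g_\ell(\rho):=\ell^2g(\rho/\ell)$. Put
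$$Y(t)^2:=\int\min(\xi^2,N^2)|\hat u(t,\xi)|^2\,d\xi,\qquad Y:=\sup_{[0,T]}Y(t),\qquad\theta:=\ell Y\le1.$$
The supremum of $\Phi$ for $u_\ell$ is $\theta^2$, and
$$|g_\ell'(\rho)|\le K\ell(1+\rho/\ell)^\kappa\le K\ell(1+Y)^\kappa(1+\rho/\theta)^\kappa.$$
So \eqref{unit} holds with $\nu=\max(\kappa,\frac12)$ and $\eps=K\ell(1+Y)^\kappa$. Moreover $\eps\le2K\ell^{1-\kappa}$ is small. By \eqref{compare} and \eqref{incr}, $\theta^2\lesssim\ell^2Y(0)^2+\eps\theta$; that is,
$$Y^2\lesssim Y(0)^2+(1+Y)^\kappa Y.$$
As $\kappa<1$, this gives $Y^2\lesssim Y(0)^2+1$, which is \eqref{kfun}. To obtain \eqref{unif}, integrate \eqref{kfun} against $N^{2s-3}dN$ over $N\ge1$, using
$$\int_1^\infty\min(\xi^2,N^2)N^{2s-3}\,dN\sim_s\min(\xi^2,|\xi|^{2s}).$$

The remaining steps prove Lemma \ref{ac}. The sign of $g'$ and the smallness of $\eps$ are not used until Step 4.

\divider{Step 2. What $\|\rho\|_X$ controls.}

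In this step the time is fixed. Call a function $f$ \emph{dominated} if $\int\Psi(|f|)\lesssim\|\rho\|_X^2$. This property is preserved by translations, sums of boundedly many terms, pointwise majorization and, by \eqref{max}, the operator $\mathcal M$.

\begin{lemma}\label{static}
(a) We have $\int_{\{\rho>4\mu\}}\rho^3\lesssim\mu\|\rho\|_X^2$. The function $\rho$ is dominated, and hence so are $\sigma$, $r$, $m$ and every $\Gamma_a$.

(b) Let $f$ be dominated and $|S|\lesssim1$. If $S_x$ is dominated, then $\|Sf\|_X\lesssim\|f\|_X+\|\rho\|_X$. If $S$ is dominated, then $\|Sf\|_2\lesssim\|\rho\|_X$.

(c) If $|f|\lesssim\sigma+r$, then $\|b'(r)f\|_X\lesssim\eps(\|f\|_X+\|\rho\|_X)$.
\end{lemma}

\begin{proof}
Let
$$G_0(x)^2:=\int_{-1}^1|\delta_a\rho(x)|^2\,\frac{da}{a^2},\qquad G:=G_0+\tau_hG_0,$$
so that $\|G\|_2\le2\|\rho\|_X$. By Cauchy--Schwarz,
\begin{equation}\label{cs}
\Bigl|\int_0^a|\delta_y\rho(x)|\,dy\Bigr|\le|a|^{3/2}G_0(x)\qquad(|a|\le1).
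\end{equation}
We claim that at any point where $\sigma>4r$,
\begin{equation}\label{point}
\sigma^2\le16a_0G^2,\qquad\text{where }a_0:=4m/\sigma\in(0,h).
\end{equation}
Indeed $\rho\ge\sigma/2$ at one of the points $x$, $x+h$. The subinterval of $[x,x+h]$ of length $a_0$ which ends at that point has mass at most $m=a_0\sigma/4$. So \eqref{cs} gives $a_0\sigma/4\le a_0^{3/2}G$.

(a) Take $h=1$, so that $r=m\le\mu\le1$. Where $\rho>4\mu$, \eqref{point} gives $\rho^3\le\sigma^3\le64\mu G^2$. This proves the first claim, and bounds $\int\Psi(\rho)$ over $\{\rho>4\}$. Where $\rho\le4$ we have $\rho^4\lesssim r^4+|\rho-r|^2$. By \eqref{diff} and the Gagliardo--Nirenberg inequality,
$$\|\rho-r\|_2\lesssim\|\rho\|_X,\qquad\|r\|_4^4\lesssim\|r\|_1^2\|r_x\|_2^2=\|\delta_1\rho\|_2^2\lesssim\|\rho\|_X^2.$$
So $\rho$ is dominated. For general $h$ use $m\le r\le\mathcal M\rho$.

(b) Write $\delta_a(Sf)=(\tau_aS)\delta_af+f\delta_aS$. With $y:=\mathcal M(S_x)$ we have $|\delta_aS|\lesssim\min(1,|a|y)$. Hence
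$$|f|^2\int_{-1}^1|\delta_aS|^2\,\frac{da}{a^2}\lesssim|f|^2\min(y,y^2)\le\Psi(|f|)+\Psi(y),$$
and the first claim follows. The second is proved in the same way, from $|S|^2\lesssim\min(|S|,|S|^2)$.

(c) By \eqref{b}, $|\delta_a(b'(r))|\lesssim\eps\min(1,|\delta_ar|/r)$. Where $r=0$ we also have $\sigma=f=0$. So it suffices to show that
$$\int_{\{r>0\}}(\sigma+r)^2\int_{-1}^1\min\Bigl(1,\frac{|\delta_ar|}r\Bigr)^2\,\frac{da}{a^2}\,dx\lesssim\|\rho\|_X^2.$$
The set $\{\sigma\le4r\}$ contributes $O(\|r\|_X^2)$, which is acceptable. At a point where $\sigma>4r$, the inequality $|m_x|\le\sigma$ and \eqref{cs} give
$$\frac{|\delta_ar|}r\le\frac{|a|\sigma+|a|^{3/2}G}m=\frac4{a_0}\Bigl(|a|+|a|^{3/2}\frac G\sigma\Bigr).$$
Use this for $|a|\le a_0$ and the bound $1$ for $|a|>a_0$. The $x$-integrand is then $O(\sigma^2/a_0+G^2)$, which is $O(G^2)$ by \eqref{point}.
\end{proof}

\divider{Step 3. The balance law for $A_h$.}

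Let $v:=\tau_hu$. Expanding the definitions gives
\begin{align*}
\rho J-J_0\Gamma&=-i\bar u^2(uv_x-u_xv)=-i(\rho\Gamma_x-\rho_x\Gamma),\\
(\tau_h\rho)J-(\tau_hJ_0)\Gamma&=iv^2(\bar v\bar u_x-\bar v_x\bar u)=i\bigl((\tau_h\rho)\Gamma_x-(\tau_h\rho_x)\Gamma\bigr).
\end{align*}
Since $m_x=\delta_h\rho$ and $m_t=-\delta_hJ_0$, subtracting these yields the key identity
\begin{equation}\label{key}
m_t\Gamma+m_xJ=i(\sigma\Gamma_x-\sigma_x\Gamma).
\end{equation}
Together with \eqref{gamma} it shows that
$$\partial_tA+\partial_x(\Theta J)=-\frac{ih}2b'(r)(\sigma\Gamma_x-\sigma_x\Gamma)-i\Theta(\delta_hV)\Gamma.$$
Moving a total derivative to the left, we obtain
\begin{equation}\label{law}
\partial_tA+\partial_xB=-iF\Gamma,\qquad B:=\Theta J+\frac{ih}2b'(r)\sigma\Gamma,
\end{equation}
with the real function
$$F:=\Theta\,\delta_hV-\frac h2b''(r)r_x\sigma-hb'(r)\sigma_x.$$
Put $V_j:=g_j(\rho)$ for $j=0,1$, and
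$$\eta:=\frac\sigma2-r,\qquad\zeta:=\frac1h\int_x^{x+h}V_0-g_0(r).$$
Then $\delta_hV_0=hg_0'(r)r_x+h\zeta_x$. When we substitute $\sigma=2r+2\eta$, the terms $hg_0'(r)r_x$ and $h(rb''(r)+2b'(r))r_x$ cancel by \eqref{b}. What remains is
\begin{equation}\label{F}
F=h\,\partial_x\bigl(\zeta-b'(r)\eta\bigr)-hb'(r)\eta_x+(\Theta-1)\delta_hV_0+\Theta\,\delta_hV_1.
\end{equation}

\begin{lemma}\label{source}
Assume \eqref{unit}. If $|S|\lesssim1$ and $S_x$ is dominated, then at each time
$$\Bigl|\int SF\Gamma_h\,dx\Bigr|\lesssim\eps(1+\eps)h^{1-\nu}\bigl(\|\Gamma_h\|_X^2+\|\rho\|_X^2\bigr).$$
\end{lemma}

\begin{proof}
Let $Q:=\|\Gamma_h\|_X+\|\rho\|_X$. Both $\eta$ and $\zeta$ are averages of differences. So \eqref{diff} and the Lipschitz bound on $g_0$ give $\|\eta\|_2\lesssim Q$ and $\|\zeta\|_2\lesssim\eps Q$. The triangle inequality gives the same bounds in $X$. With Lemma \ref{static}(b) and (c) we get
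$$\|\eta\|_{H^{1/2}}+\|S\Gamma\|_X\lesssim Q,\qquad\|\zeta\|_{H^{1/2}}+\|b'(r)\eta\|_{H^{1/2}}+\|b'(r)S\Gamma\|_X\lesssim\eps Q.$$
By \eqref{dual}, the first two terms of \eqref{F} contribute $O(\eps hQ^2)$. By \eqref{theta} and Lemma \ref{static}(b), the third contributes at most
$$C\eps h\|m\Gamma\|_2\|\delta_hV_0\|_2\lesssim\eps^2hQ^2.$$

For the last term, let $w$ equal $\max(\rho,\tau_h\rho)$ where this exceeds $16\theta$, and $0$ elsewhere. Since $\mu\le4\theta$, Lemma \ref{static}(a) gives $\int w^3\lesssim\theta Q^2$. On the support of $w$ we have $|\Gamma|\le w$ and $|\delta_h\rho|\le w$. Using \eqref{split} and $\nu\ge\frac12$,
$$|\Gamma\,\delta_hV_1|\lesssim\eps\theta^{-\nu}w^{1+\nu}|\delta_h\rho|\le\eps\theta^{-\nu}w^{3\nu}|\delta_h\rho|^{2-2\nu}.$$
By H\"older's inequality and \eqref{diff}, the integral of this is
$$O\bigl(\eps\theta^{-\nu}(\theta Q^2)^\nu(hQ^2)^{1-\nu}\bigr)=O(\eps h^{1-\nu}Q^2).$$
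Finally $|\Theta|\lesssim1+\eps$.
\end{proof}

\divider{Step 4. The interaction Morawetz estimate.}

From now on $\eps$ is small, so that $\frac12\le\Theta\le2$. For $a\ge0$ define
$$I_{a,h}:=\Im\iint\sgn(x-y-a)A_h(x)\overline{A_h(y)}\,dx\,dy,\qquad I_a:=\int_0^1I_{a,h}\,\frac{dh}h.$$
The sine integral $\operatorname{Si}(k):=\int_0^1\sin(kh)\,dh/h$ is odd, and $\operatorname{Si}(k)\sim\min(1,k)$ for $k>0$.

We first show that
\begin{equation}\label{Ibound}
|I_a|\lesssim\theta.
\end{equation}
By \eqref{theta}, replacing $A_h$ with $\Gamma_h$ changes $I_a$ by $O(\eps\theta)$. Next,
$$\Gamma_h(y+z)\overline{\Gamma_h(y)}=\Gamma_z(y+h)\overline{\Gamma_z(y)}.$$
So by Plancherel in $y$ the resulting functional equals
$$\iint\sgn(z-a)\operatorname{Si}(k)|\hat\Gamma_z(k)|^2\,dk\,dz.$$
Plancherel in $z$ gives $\int|\hat\Gamma_z(k)|^2dz=\int|\hat u(\xi)|^2|\hat u(\xi-k)|^2d\xi$. The functional is therefore bounded by a constant times
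$$\iint\min(1,|\xi-\xi'|)|\hat u(\xi)|^2|\hat u(\xi')|^2\,d\xi\,d\xi'\le2\int\min(1,|\xi|)|\hat u|^2\,d\xi\le2\theta.$$
This proves \eqref{Ibound}.

Now differentiate in time. By \eqref{law},
$$\partial_tI_{a,h}=2\Im\int\bigl((\tau_aB)\bar A-(\tau_aA)\bar B\bigr)\,dx+\mathcal R.$$
Up to conjugation, $\mathcal R$ consists of two integrals $\int SF\Gamma$, in which $S$ is a translate of $\sgn*\bar A$ times a constant of modulus one. Such an $S$ is bounded and $S_x$ is dominated. So Lemma \ref{source} gives
\begin{equation}\label{R}
|\mathcal R|\lesssim\eps h^{1-\nu}\bigl(\|\Gamma_h\|_X^2+\|\rho\|_X^2\bigr).
\end{equation}
Put $P:=\Gamma_a$, $\tilde P:=\tau_hP$ and $\beta:=b'(r)\sigma$. Another direct expansion gives
$$(\tau_aJ)\bar\Gamma-(\tau_a\Gamma)\bar J=-i(\tilde P_x\bar P-\tilde P\bar P_x).$$
Hence $\partial_tI_{a,h}=\mathcal K+\mathcal P+\mathcal R$, where
\begin{align}
\mathcal K&:=-2\int\Theta\,(\tau_a\Theta)\Re(\tilde P_x\bar P-\tilde P\bar P_x)\,dx,\notag\\
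\mathcal P&:=h\int(\Theta\,\tau_a\beta+\beta\,\tau_a\Theta)\Re\bigl((\tau_a\Gamma)\bar\Gamma\bigr)\,dx.\label{P}
\end{align}

Consider $\mathcal K$, and write $\Theta\,\tau_a\Theta=1+W$. By \eqref{theta}, the function $W/(\eps h)$ is bounded, and both it and its derivative are dominated. Lemma \ref{static}(b) then gives
$$\|WP\|_{H^{1/2}}+\|W\tilde P\|_{H^{1/2}}\lesssim\eps h(\|\Gamma_a\|_X+\|\rho\|_X).$$
Using \eqref{dual} for the terms with $W$, and Plancherel for the others, we find
\begin{equation}\label{K}
\mathcal K=4\int k\sin(kh)|\hat\Gamma_a(k)|^2\,dk+O\bigl(\eps h(\|\Gamma_a\|_X^2+\|\rho\|_X^2)\bigr).
\end{equation}

The term $\mathcal P$ is the only place where we use $g'\ge0$. By \eqref{b} it gives $0\le\beta\lesssim\eps\sigma$. Also $\Re((\tau_a\Gamma)\bar\Gamma)\ge-\frac12|\delta_a\Gamma|^2$. With $y:=\sigma+\tau_a\sigma$ we have $|\delta_a\Gamma|\le y$, and so $y|\delta_a\Gamma|^2\le|\delta_a\Gamma|^2+\Psi(y)$. By \eqref{diff} and Lemma \ref{static}(a),
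\begin{equation}\label{Plow}
\mathcal P\ge-C\eps h\bigl((1+a)^2\|\Gamma_h\|_X^2+\|\rho\|_X^2\bigr).
\end{equation}

Let
$$D_a:=\int_0^T\|\Gamma_a\|_X^2\,dt,\qquad D:=\sup_{0\le a\le1}D_a.$$
These are finite because $u$ is regular. Integrate \eqref{R}, \eqref{K} and \eqref{Plow} against $dt\,dh/h$. Since $k\operatorname{Si}(k)\sim\min(|k|,k^2)$ and $\int_0^1h^{-\nu}dh<\infty$, \eqref{Ibound} gives
\begin{equation}\label{boot}
D_a\lesssim\theta+\eps D_a+\eps(1+a)^2D.
\end{equation}
Taking the supremum over $0\le a\le1$, we get $D\lesssim\theta$ when $\eps$ is small. Inserting this in \eqref{boot} proves \eqref{mor}.

\divider{Step 5. The increment of the modified energy.}

By \eqref{law}, $\partial_t\int A_h\,dx=-i\int F\Gamma_h\,dx$. So Lemma \ref{source} with $S=1$ gives
\begin{equation}\label{last}
|E(t)-E(0)|\lesssim\eps D.
\end{equation}
Since $D\lesssim\theta$, this is \eqref{incr}. The proofs of Lemma \ref{ac} and Theorem \ref{main} are complete.

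\section{Proof of Theorem \ref{asymp}}

We again assume $\|u_0\|_2=1$. Constants may depend on $K$ and $\kappa$.

\divider{Step 1. The spacetime bounds.}

Let $u$ be regular, and fix a small $\ell$. Then $u_\ell$ obeys \eqref{unit} with $\theta=1$ and $\eps=K\ell^{1-\kappa}$. So \eqref{mor} and Lemma \ref{static}(a) give (i) for $u_\ell$ when $a\ge0$. Negative $a$ are covered by $\Gamma_{-a}=\tau_{-a}\bar\Gamma_a$. Undoing the scaling changes these quantities by bounded factors. General solutions follow by approximation and Fatou's lemma.

\divider{Step 2. Decay of the local mass.}

Dividing \eqref{kfun} by $N^2$ shows that the measures $|\hat u(t)|^2d\xi$, $t\in\R$, are tight. By the local theory, $\|u(t+t')-e^{it'\partial_x^2}u(t)\|_2\to0$ as $t'\to0$, uniformly in $t$. These two facts show that $u:\R\to L^2$ is uniformly continuous.

Hence, if $\mu(t_n)\ge c>0$ along a sequence $t_n\to\infty$, then $\mu\ge c/2$ on intervals of a fixed length around each $t_n$. On these intervals $\int\Psi(\rho)\,dx$ is bounded below, contradicting (i). So $\mu(t)\to0$ as $t\to\infty$.

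\divider{Step 3. Convergence of the frequency distribution.}

We claim that $\int e^{ih\xi}|\hat u(t)|^2d\xi$ converges as $t\to\infty$, for each $h>0$. Rescaling only changes $K$, so we may take $h=1$. Write $\alpha(t):=\int\Gamma_1\,dx$.

For a regular solution, \eqref{unit} holds with $\theta=1$ and $\eps=K$. By Lemma \ref{source} and (i), the function $\int A_1\,dx$ has total variation $O(1)$. By \eqref{theta} it differs from $\alpha$ by $O(\mu)$. Thus for any $t_1<\dots<t_{2n}$,
$$\sum_{i=1}^n|\alpha(t_{2i})-\alpha(t_{2i-1})|\lesssim1+\sum_{i=1}^{2n}\mu(t_i).$$
Both sides are continuous under $L^2$ limits, so this holds for every solution. If $\alpha$ had no limit, then by Step 2 we could choose the $t_i$ so that $\mu(t_i)\le2^{-i}$ while each term on the left exceeds a fixed positive constant. This is impossible for large $n$, and the claim follows.

A tight family of measures whose Fourier transforms converge pointwise converges weakly, with no loss of mass. If $u_0\in H^s$, integrating \eqref{kfun} against $N^{2s-3}dN$ over $N\ge R$ shows that
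$$\sup_t\int_{|\xi|>R}|\xi|^{2s}|\hat u(t,\xi)|^2\,d\xi\to0\qquad\text{as }R\to\infty.$$
So $\|u(t)\|_{H^s}$ converges as well. Negative times follow by time reversal.

\section{Proof of Theorem \ref{h2}}

\divider{Step 0. Reductions, and the modified energy.}

Constants now depend on $g$ and $\|u_0\|_{H^1}$. The conservation laws bound $u$ in $H^1$, hence in $L^\infty$. The mollification \eqref{moll} preserves the hypotheses on $g$, uniformly on bounded sets. Solutions bounded in $L^\infty$ depend continuously in $L^2$ on the data and on $g$, by Gronwall's inequality. So it suffices to treat regular solutions on $[0,T]$.

In this section we use the following functions of $\rho$:
$$U:=\int_0^\rho g,\qquad b:=\frac U\rho,\qquad\Pi:=\rho g-U=\int_0^\rho yg'(y)\,dy,\qquad H:=\int_0^\rho b\,\Pi'.$$
We have $\rho b'+b=g$ and $\rho b''+2b'=g'$. On the range of $\rho$, the functions $g'$, $b'$, $\rho g''$ and $\rho b''$ are bounded, and
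$$0\le b\le g,\qquad0\le H\le b\Pi,\qquad g^2=2\int_0^\rho gg'\lesssim\Pi.$$
Define
$$j:=\Im(\bar uu_x),\qquad e:=|u_x|^2,\qquad q:=\Im(\bar u_xu_{xx}),\qquad f:=|u_{xx}|^2,$$
and
$$E_2:=\int(f+6be)\,dx,\qquad Y:=\sup_{[0,T]}\|u_{xx}\|_2.$$

\begin{lemma}\label{ac2}
We have $|E_2(t)-E_2(0)|\lesssim1+Y$ on $[0,T]$.
\end{lemma}

\divider{Step 1. Lemma \ref{ac2} implies the theorem.}

Since $\int be=O(1)$, the lemma gives $Y^2\le\|u_0\|_{H^2}^2+C(1+Y)$, and the theorem follows.

\divider{Step 2. Four balance laws.}

We have
$$\bar uu_x=\tfrac12\rho_x+ij,\qquad\bar uu_{xx}=\tfrac12\rho_{xx}-e+ij_x,\qquad\bar u_xu_{xx}=\tfrac12e_x+iq.$$
Taking moduli and products of these gives
\begin{gather}
\rho e=j^2+\tfrac14\rho_x^2,\qquad\rho f=(\tfrac12\rho_{xx}-e)^2+j_x^2,\label{id1}\\
jq=e^2-\tfrac12e\rho_{xx}+\tfrac14\rho_xe_x,\label{id2}\\
je_x=2j_xe-\rho_xq,\qquad\rho q=je+\tfrac12(\rho_xj_x-j\rho_{xx}).\label{id3}
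\end{gather}
Differentiating \eqref{nls} in $x$, we obtain
\begin{gather}
e_t+2q_x=-2V_xj,\label{et}\\
q_t+\partial_x\bigl(2f-\tfrac12e_{xx}+\tfrac12V_x\rho_x\bigr)=V_x\rho_{xx}-3V_xe.\label{qt}
\end{gather}
The local laws for the mass, momentum and energy are
\begin{align}
\rho_t+\partial_x(2j)&=0,\tag{L0}\\
j_t+\partial_x\bigl(2e-\tfrac12\rho_{xx}+\Pi\bigr)&=0,\tag{L1}\\
\partial_t(e+U)+\partial_x(2q+2gj)&=0.\tag{L2}
\end{align}
From (L0), (L1) and the derivative of the first identity in \eqref{id1},
$$\partial_t(bj)+\partial_x\bigl((g+b)e-\tfrac12b\rho_{xx}+H\bigr)=V_xe.$$
Adding three times this to \eqref{qt} gives a fourth law,
\begin{equation}\tag{L3}
\partial_t(q+3bj)+\partial_xP_3=g'\rho_x\rho_{xx},
\end{equation}
where
$$P_3:=2f-\tfrac12e_{xx}+\tfrac12g'\rho_x^2+3(g+b)e-\tfrac32b\rho_{xx}+3H.$$

\divider{Step 3. Spacetime bounds.}

Double integrals below are over $[0,T]\times\R$. Suppose that $\partial_ta_1+\partial_xp_1=0$ and $\partial_ta_2+\partial_xp_2=R$. Differentiating $\int_{y<x}a_1(y)a_2(x)\,dy\,dx$ in time shows that
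$$\Bigl|\iint(a_1p_2-a_2p_1)\Bigr|\le\|a_1\|_{L^\infty_tL^1_x}\bigl(2\|a_2\|_{L^\infty_tL^1_x}+\|R\|_{L^1_{t,x}}\bigr).$$
For the pair (L0), (L1) this is the estimate of \cite{PV}, \cite{CGT}:
\begin{equation}\label{pv}
\iint(\rho_x^2+\rho\Pi)\lesssim1.
\end{equation}
Put $W^2:=\iint(\rho_{xx}^2+j_x^2+\Pi e)$. We next use the pairs (L1), (L2) and (L0), (L3). By \eqref{id2}, $\int jq=\int(e^2+\frac34\rho_xe_x)$. We substitute this and \eqref{id1}, integrate by parts, and discard multiples of $\rho_x^2$ and $\rho\Pi$ with bounded coefficients by \eqref{pv}. The results are
\begin{align}
\iint(\rho_xe_x+\Pi e)&=O(1),\label{m12}\\
\iint\bigl(\tfrac12\rho_{xx}^2+2j_x^2+\rho_xe_x+3\Pi e\bigr)&=O(1+Y+W).\notag
\end{align}
Subtracting, we get $W^2\lesssim1+Y+W$, and so
\begin{equation}\label{W}
W^2\lesssim1+Y.
\end{equation}

We need one more quantity. Let $Z:=|\rho_x|(e/\rho)^{1/2}$ where $\rho>0$, and $Z:=0$ elsewhere. Then $Z\le2e$, so $Z\in L^2_{t,x}$. By \eqref{id1},
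\begin{equation}\label{Zpt}
|j\rho_x|\le\rho Z,\qquad\rho_x^2\le2\rho Z.
\end{equation}
Differentiate the first identity in \eqref{id1} and multiply by $\rho_x/\rho$. With \eqref{Zpt} this gives
$$Z^2\le Z(2|j_x|+|\rho_{xx}|)-\rho_xe_x,$$
which also holds where $\rho=0$, since $\rho_x=0$ there. Now \eqref{m12} and \eqref{W} imply
\begin{equation}\label{Z}
\iint Z^2\lesssim1+W^2\lesssim1+Y.
\end{equation}

\divider{Step 4. The increment of the modified energy.}

From \eqref{nls}, (L0) and \eqref{et},
\begin{align*}
\partial_t\int f&=-\int(4g'\rho_xq+2V_{xx}j_x),\\
\partial_t\int be&=\int(2b'\rho_xq-2b'j_xe-2bV_xj).
\end{align*}
Let $\omega:=\rho_xj_x-j\rho_{xx}$. By \eqref{id3}, $\partial_x(\rho q)+\rho_xq=3j_xe+\frac12\omega_x$. Multiplying by $b'$ and integrating,
$$3\int b'j_xe=\int(b'-\rho b'')\rho_xq+\frac12\int b''\rho_x\omega.$$
In $\partial_tE_2$ the coefficient of $\rho_xq$ is thus $4(\rho b''+2b'-g')=0$, and
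$$\partial_tE_2=-\int\bigl(2V_{xx}j_x+2b''\rho_x\omega+12bV_xj\bigr).$$
By \eqref{Zpt},
$$|V_{xx}|\lesssim|\rho_{xx}|+Z,\qquad|b''\rho_x\omega|\lesssim Z(|j_x|+|\rho_{xx}|).$$
Also $|V_x|\lesssim|\rho_x|$ and $(bj)^2\le g^2\rho e\lesssim\Pi e$. So Cauchy--Schwarz, with \eqref{pv}, \eqref{W} and \eqref{Z}, gives $\int_0^T|\partial_tE_2|\,dt\lesssim1+Y$. This proves Lemma \ref{ac2}, and with it Theorem \ref{h2}.

\section{Proof of Theorem \ref{foc}}

We follow Section \ref{main-sec}, with $\ell$, $Y$, $\theta$ and $\eps$ as in Step 1 there. Constants depend on $K$ and $\kappa$. Only the bound \eqref{Plow} needs to be replaced.

The rescaled nonlinearity obeys $|g_\ell'(\rho)|\lesssim\ell+\ell^{1-\kappa}\rho^\kappa$. Since $16\theta\le16$, \eqref{b} gives
$$|b'(r)|\lesssim\ell+\ell^{1-\kappa}\min(r,1)^\kappa.$$
The function $y:=\sigma+r+\tau_a(\sigma+r)$ is dominated and has integral $6$. By \eqref{P},
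$$|\mathcal P|\lesssim h\int\bigl(\ell+\ell^{1-\kappa}\min(y,1)^\kappa\bigr)y^3\,dx.$$
Let $\delta>0$. If $R$ is large and $\ell$ is small, depending on $\delta$, then the integrand is at most $\delta\Psi(y)$ where $y\ge R\ell$. Where $y<R\ell$ it is at most $C_R\ell^3y$. Hence
$$|\mathcal P|\lesssim h\bigl(\delta\|\rho\|_X^2+C_\delta\ell^3\bigr).$$
The rescaled time interval has length $T/\ell^2$. So, for a fixed small $\delta$, the argument leading to \eqref{boot} now gives $D\lesssim\theta+\ell T$. By \eqref{compare} and \eqref{last},
$$\theta^2\lesssim\ell^2Y(0)^2+\eps(\theta+\ell T),\qquad\text{that is,}\qquad Y^2\lesssim Y(0)^2+(1+Y)^\kappa(Y+T).$$
Put $L:=(1+T)^{1/(2-\kappa)}$. By Young's inequality and the trivial bound $Y\le N$,
$$Y^2\lesssim Y(0)^2+\min(N^2,L^2)\qquad(N\ge1).$$
This passes to general solutions by approximation. Integrating it against $N^{2s-3}dN$ over $N\ge1$ gives $\|u(t)\|_{H^s}^2\lesssim_s\|u_0\|_{H^s}^2+L^{2s}$ for $0\le t\le T$, which proves the theorem.

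\end{document}
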